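\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{openproblem}[theorem]{Open Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\zo}{\{0,1\}}
\newcommand{\Maj}{\mathrm{Maj}}
\newcommand{\HW}{\mathrm{HW}}
\newcommand{\SW}{\mathsf{SW}}
\newcommand{\F}{\mathbb{F}}

\title{The switching complexity of majority}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every switching network (contact scheme) for the majority of $n$ bits has
\[ \Omega(n\log n) \]
edges. The best earlier bound we know of is $\Omega(n\log\log\log^* n)$ (Razborov '90). It follows that deterministic branching programs for majority have size $\Omega(n\log n)$ at every width. This was known for bounded width, while the general bound was $\Omega(n\log n/\log\log n)$ (Babai et al.\ '90). The result survives arbitrary post-processing: if $\Maj_n=h(g_1,\ldots,g_m)$ for any function $h$, then networks for $g_1,\ldots,g_m$ need $\Omega(n\log(n/m))$ edges in total. We also raise the lower bound for span programs over $\F_2$ from $\Omega(n\log\log\log^* n)$ (Karchmer and Wigderson '93) to $\Omega(n\log\log n)$.

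Our proofs for post-processing and for span programs carry tools of Lecomte, Ramakrishnan and Tan for compositions of local functions over to models that have no locality. The main new ingredient is a lemma that constructs an analogue of their ``buffer variables'' in an arbitrary graph.
\end{abstract}

\section{Introduction}

The cost of counting with switches is one of the oldest questions in circuit complexity: networks for symmetric functions appear already in the work of Shannon~\cite{Sha38}. The relevant complexity measure is the following.

\begin{definition}[switching complexity]
A \emph{switching network} is an undirected multigraph with two terminals $s$ and $t$, in which each edge is labeled by a literal $x_i$ or $\neg x_i$. An edge \emph{conducts} on input $x$ if its literal is true, and the network accepts $x$ if a conducting path joins $s$ to $t$. The \emph{size} of a network is its number of edges, and $\SW(f)$ is the least size of a network computing $f$.
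\end{definition}

A function that depends on all of its variables needs $n$ edges, and for parity $O(n)$ edges are enough. Counting is not much more expensive. By working modulo small primes, Lupanov~\cite{Lup65} tested whether the Hamming weight $|x|$ equals a given number with $O(n\log^2 n/\log\log n)$ edges. Sinha and Thathachar~\cite{ST97} obtained size $o(n\log^3 n)$ for the majority function $\Maj_n$, which accepts when $|x|\ge n/2$.

Lower bounds have depended heavily on the shape of the network. For branching programs of bounded width, majority requires size $\Omega(n\log n)$~\cite{AM88,BPRS90}. For branching programs of any width the bound drops to $\Omega(n\log n/\log\log n)$~\cite{BPRS90}, and for general networks it drops to $\Omega(n\log\log\log^* n)$~\cite{Raz90}. To our knowledge these bounds have stood since 1990, leaving the following question.

\begin{openproblem}\label{op}
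Does the $\Omega(n\log n)$ lower bound for majority hold for branching programs of unbounded width? Does it hold for all switching networks?
\end{openproblem}

\subsection{This work}

We answer both parts affirmatively.

\begin{theorem}[Main theorem]\label{thm:main}
$\SW(\Maj_n)\ge\Omega(n\log n)$. More generally, if $\Maj_n=h(g_1,\ldots,g_m)$ for some $m\le n$ and an arbitrary function $h:\zo^m\to\zo$, then
\[ \SW(g_1)+\cdots+\SW(g_m)\ \ge\ \Omega\Big(n\log\frac nm\Big). \]
\end{theorem}

The same bounds hold for testing whether $|x|=\lceil n/2\rceil$ (Theorem~\ref{thm:networks}), so Lupanov's construction is optimal up to a factor $O(\log n/\log\log n)$. We do not close this remaining gap.

The second statement must weaken as $m$ grows. Split the input into blocks of $b$ variables, and output the bits of the weight of each block modulo each prime up to $O(\log b)$. This takes $m=O(\frac nb\log b)$ networks of total size $O(n\log^2 b)$.

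\subsection{Motivation and implications}

\subsubsection{Branching programs of unbounded width}

Take a deterministic branching program with $L$ nodes, merge its accepting sinks, and forget the directions of its edges. On any input, each non-sink node has exactly one conducting outgoing edge. The conducting edges therefore form a forest with one sink in each tree, and the source is connected to the accepting sink exactly when the program accepts. So the program is a switching network of size at most $2L$.

\begin{corollary}
Every deterministic branching program for $\Maj_n$ has $\Omega(n\log n)$ nodes.
\end{corollary}

The program need not be layered or oblivious. Any asymptotic improvement to this corollary would also improve the bounded-width bound of~\cite{AM88,BPRS90}.

\subsubsection{Span programs}

A \emph{span program} over a field $\F$ consists of a target vector and a list of vectors labeled by literals. It accepts $x$ if the vectors with true literals span the target, and its size is the length of the list. Karchmer and Wigderson~\cite{KW93} introduced this model and showed that over $\F_2$ the size of majority lies between $\Omega(n\log\log\log^* n)$ and $O(n\log n)$. A linear-algebraic version of our argument improves their lower bound.

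\begin{theorem}\label{thm:span-intro}
Every span program for $\Maj_n$ over a finite field $\F$ has size $\Omega(n\log\log n/\log|\F|)$.
\end{theorem}

Some dependence on the field is necessary, since polynomial interpolation gives size $n$ when $|\F|>n$. Span programs over $\F_2$ simulate parity branching programs with a constant-factor overhead~\cite{KW93}, so the bound $\Omega(n\log\log n)$ applies to those as well.

\subsection{Our techniques}

\paragraph*{Free, control and buffer variables.}
Lecomte, Ramakrishnan and Tan~\cite{LRT22} studied representations $\Maj_n=h(g_1,\ldots,g_m)$ in which each $g_j$ depends on few variables. We use two of their ideas. The first, which we need for post-processing, is that if a list of bits determines the Hamming weight, and a variable affects few of those bits, then the list reveals information about that variable. The second, which we use for span programs and which has a parallel in our proof for networks, is a way to make majority disclose a Hamming weight. The variables are divided into three sets: the \emph{free} variables are the ones being counted, the \emph{control} variables move the threshold, and the \emph{buffer} variables are fixed so as to keep the other two sets apart.

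\paragraph*{Buffers without locality.}
In~\cite{LRT22} the buffer contains every variable that shares an inner function with a control variable. A single network reads all the variables, so this choice would leave none of them free. Moreover, fixing a variable \emph{contracts} its conducting edges, which brings the remaining edges closer together.

Our key lemma shows that an almost perfect buffer exists anyway.

\begin{lemma}[key lemma, informally]
Suppose that each variable labels at most $q$ edges. Then one can keep a $2^{-O(q)}$ fraction of the variables as free and as many as control, and set the rest to $0$, so that free edges and control edges meet in only $O(q)$ vertices.
\end{lemma}

Nothing is assumed about the graph, which may be an expander with no small separator. The proof lays the edges out along an Euler circuit, and arranges for every place where the two kinds of edges might meet to be contracted into one of $O(q)$ vertices.

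\paragraph*{From networks to compositions.}
What happens at those vertices can be described by $O(q)$ bits. Adding these bits to the outputs of the networks gives a representation of the Hamming weight in which each variable affects only $O(q)$ bits. The information bound of~\cite{LRT22} then applies.

\subsection{Related work}

\paragraph*{Ramsey-theoretic bounds for branching programs.}
Pudl\'ak~\cite{Pud84} proved a superlinear bound for unrestricted branching programs computing majority. The stronger bounds of Alon and Maass~\cite{AM88} and of Babai, Pudl\'ak, R\"odl and Szemer\'edi~\cite{BPRS90} find two sets of variables between which the program rarely alternates, and then splice two computations together. We owe two things to these papers. The case of our key lemma in which the graph is a path is essentially their Ramsey-type lemma, which we use as a subroutine (Lemma~\ref{lem:line}). Our Lemma~\ref{lem:splice} is a splicing argument of the same kind as theirs.

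\paragraph*{The approximation method.}
Superlinear bounds for switching networks computing symmetric functions go back to Grinchuk; see the survey~\cite{Raz91}. Razborov~\cite{Raz90} proved his bound by the method of approximations, and~\cite{KW93} adapted that proof to span programs. Razborov's bound also holds for networks with directed edges, which our proof does not cover.

\paragraph*{Nechiporuk's method.}
Counting subfunctions~\cite{Nec66} gives bounds of $\Omega(n^2/\log^2 n)$ for switching networks computing suitably designed functions. A symmetric function has too few subfunctions for this method to give a superlinear bound.

\section{Preliminaries}

Logarithms are in base $2$, multigraphs may have loops, and $\HW_\ell$ is the function $x\mapsto|x|$ on $\zo^\ell$.

\subsection{Thresholds and restrictions}

We use only one property of majority.

\begin{definition}
Let $1\le k\le n$. A function $f:\zo^n\to\zo$ \emph{starts at $k$} if it rejects every input of weight less than $k$ and accepts every input of weight exactly $k$.
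\end{definition}

Both $\Maj_n$ and the test $|x|=\lceil n/2\rceil$ start at $\lceil n/2\rceil$.

By a \emph{device} we mean either a span program, or a collection of vertex-disjoint networks together with a function $h$ of their outputs. In the second case the size is the total number of edges. A variable is \emph{queried} once for each edge or vector labeled by one of its literals.

To fix a variable in a network, we contract its conducting edges and delete its other edges. To fix a variable in a span program, we take the quotient by its vectors with true literals and delete its other vectors. Neither operation increases the number of queries to any other variable.

\subsection{Bounding the queries to each variable}

\begin{lemma}\label{lem:wlog}
Suppose that $f:\zo^n\to\zo$ starts at $k\le\lceil n/2\rceil$ and is computed by a device of size $S$. Let $N=\lceil n/2\rceil$ and $q=\lfloor 2S/n\rfloor$. Then $S\ge n$, so $q\ge2$. Moreover, for every $1\le\ell\le k$, some restriction of the device has $N$ variables, queries each of them at most $q$ times, and computes a function that starts at $\ell$.
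\end{lemma}

\begin{proof}
Turning any $1$ of a weight-$k$ input into a $0$ changes $f$. Hence every variable is queried, and $S\ge n$. Fewer than $n/2$ variables are queried more than $2S/n$ times, so we can keep $N$ variables that are each queried at most $q$ times. The other variables number $\lfloor n/2\rfloor\ge k-\ell$. Set $k-\ell$ of them to $1$ and the rest to $0$.
\end{proof}

\subsection{The information bound}

The next lemma is due to~\cite{LRT22}. We include a short proof in order to have explicit constants.

\begin{lemma}[\cite{LRT22}]\label{lem:info}
Suppose that $\HW_\ell=h(z_1,\ldots,z_M)$, where $z_j:\zo^\ell\to\zo$, and that at most $r$ of the functions $z_j$ depend on any one variable. Then $M\ge\ell\cdot2^{-2r-1}$.
\end{lemma}

\begin{proof}
Let $X$ be uniform on $\zo^\ell$ and let $Z=(z_1(X),\ldots,z_M(X))$. Fix $i$. Write a value of $Z$ as $(u,v)$, where $u$ lists the outputs that depend on $x_i$. Let $\varphi(u,v)$ be the number of distinct values $h(u',v)$ that are smaller than $h(u,v)$, so that $0\le\varphi<2^r$.

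Changing $x_i$ from $0$ to $1$ preserves $v$ and increases the weight, so it increases $\varphi$ by at least $1$. Let $\mu_0$ and $\mu_1$ be the distributions of $Z$ given $X_i=0$ and given $X_i=1$. The means of $\varphi$ under them differ by at least $1$, so their total variation distance is at least $2^{-r}$. Each is thus at distance at least $2^{-r-1}$ from their average $\mu$, and Pinsker's inequality gives
\[ \mathrm I[X_i:Z]=\tfrac12 \mathrm{KL}(\mu_0\|\mu)+\tfrac12\mathrm{KL}(\mu_1\|\mu)\ge2^{-2r-1}. \]
Since the $X_i$ are independent, $M\ge\mathrm I[X:Z]\ge\sum_i\mathrm I[X_i:Z]\ge\ell\cdot2^{-2r-1}$.
\end{proof}

\section{Rarely queried variables can be kept apart}\label{sec:key}

\paragraph*{A lemma about graphs.}
Our key lemma makes no reference to computation. Given sets of edges $E_1,\ldots,E_N$ and $A\subseteq[N]$, write $E_A=\bigcup_{i\in A}E_i$.

\begin{lemma}[key lemma]\label{lem:key}
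Let $d,\ell\ge1$ and $N\ge2^{16d}\ell$ be integers. Let $G$ be a multigraph whose edges are partitioned into sets $E_1,\ldots,E_N$ of size at most $d$. Then there are disjoint sets $A,B\subseteq[N]$ of size $\ell$ such that, after all edges outside $E_A\cup E_B$ are contracted, at most $16d$ vertices are incident with both $E_A$ and $E_B$.
\end{lemma}

The number of these vertices does not depend on $\ell$. A random choice of $A$ and $B$ would not achieve this: already on a path with $d=1$ it gives $\Omega(\ell)$ such vertices. We prove the lemma in Section~\ref{sec:proof}.

\paragraph*{A buffer for networks, assuming Lemma~\ref{lem:key}.}
Consider networks whose variables are split into two sets $A$ and $B$. Each edge is an \emph{$A$-edge} or a \emph{$B$-edge} according to its label. Call a vertex \emph{shared} if it is incident with edges of both kinds.

\begin{corollary}\label{cor:buffer}
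Suppose that a collection of vertex-disjoint networks has $N\ge2^{32q}\ell$ variables, each queried at most $q$ times. Then there are disjoint sets $A,B$ of $\ell$ variables each such that, after all other variables are set to $0$, the networks have at most $32q$ shared vertices in total.
\end{corollary}

\begin{proof}
Form $G$ from the union of the networks by keeping each edge labeled $\neg x_i$ and replacing each edge labeled $x_i$ with two loops, one at each endpoint. Let $E_i$ consist of the edges and loops that come from variable $i$, and apply Lemma~\ref{lem:key} with $d=2q$.

Setting $x_i=0$ in the networks identifies the same vertices as contracting $E_i$ in $G$. Also, a vertex is incident with $E_i$ in $G$ exactly when it is incident with an edge of variable $i$ in the networks. So the shared vertices are the ones counted by the lemma.
\end{proof}

\section{From majority to Hamming weight}

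\subsection{Tools for the reduction}\label{sec:tools}

Throughout this subsection we have $m$ vertex-disjoint networks on the variables $A\cup B$, where $|A|=|B|=\ell$, with at most $c$ shared vertices in total. The variables in $A$ are free and those in $B$ are the control variables. We write an input as $(a,b)\in\zo^A\times\zo^B$.

\paragraph*{Mixed networks.}
Call a network \emph{mixed} if it has a shared vertex. In a network that is not mixed, all edges in the connected component of $s$ are of one kind, so its output is a function of $a$ alone or of $b$ alone. At most $c$ networks are mixed. Let $J$ consist of the shared vertices and the terminals of the mixed networks, so that $|J|\le3c$.

\paragraph*{Records.}
For a set of edges $P$, let $\partial P$ be the set of vertices of odd degree in $P$, and let $P_A$ and $P_B$ be the sets of $A$-edges and $B$-edges in $P$. The \emph{record} $R(a,b)$ lists, for each mixed network, its output on $(a,b)$ and a set of its vertices:
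\begin{itemize}
\item If the network accepts, fix a conducting path $P$ from $s$ to $t$, and list $\partial P_A$.
\item If the network rejects, list the vertices of $J$ that are joined to $s$ by a conducting path.
\end{itemize}
In the first case $\partial P_A\subseteq J$ as well. Indeed, a non-terminal vertex has even degree in $P$, so if its degree in $P_A$ is odd then it is also incident with $P_B$. A record can therefore be written with one bit per mixed network and one bit per vertex of $J$, which is at most $4c$ bits.

The record omits the order in which $P$ visits the shared vertices. Storing that order would take $\Theta(c\log c)$ bits and cost us a factor $\log\log n$ in the end.

\begin{lemma}[splicing]\label{lem:splice}
If $R(a,b)=R(a',b')$, then each mixed network has the same output on $(a,b')$ as on $(a',b')$.
\end{lemma}

\begin{proof}
Fix a mixed network. We may assume $s\ne t$, since otherwise it accepts everything. It has the same output on $(a,b)$ and $(a',b')$, so there are two cases.

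Suppose it accepts both, and let $P$ and $P'$ be the two chosen paths. The edges of $P_A\cup P'_B$ conduct on $(a,b')$, and
\[ \partial(P_A\cup P'_B)=\partial P_A\mathbin{\triangle}\partial P'_B=\partial P'_A\mathbin{\triangle}\partial P'_B=\{s,t\}. \]
Every component of a graph has an even number of odd-degree vertices, so these edges connect $s$ to $t$.

Suppose it rejects both, and let $C$ and $C'$ be the sets of vertices reachable from $s$ on the two inputs. These sets agree on $J$. Define $C''$ to agree with $C$ on the vertices incident with an $A$-edge, and with $C'$ on all other vertices. Since shared vertices lie in $J$, the set $C''$ agrees with $C'$ on every vertex incident with a $B$-edge. Hence no $A$-edge that conducts on $a$ leaves $C''$, and neither does any $B$-edge that conducts on $b'$. As $s\in C''$ and $t\notin C''$, the network rejects $(a,b')$.
\end{proof}

\paragraph*{Control variables.}
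For $0\le j\le\ell$, fix an assignment $b_j\in\zo^B$ of weight $\ell-j$. Pairing $a$ with $b_{|a|}$ brings the total weight to exactly $\ell$. We take the record of this input.

\begin{lemma}\label{lem:control}
Suppose that some function of the outputs of the $m$ networks starts at $\ell$, and that each variable is queried at most $q$ times. Then $\HW_\ell$ is a function of at most $m+4c$ boolean functions, of which at most $q+4c$ depend on any one variable.
\end{lemma}

\begin{proof}
Let $z(a)$ consist of the outputs of the unmixed networks that are functions of $a$ alone, followed by the bits of $R(a,b_{|a|})$. There are at most $m+4c$ bits. A variable affects at most $q$ bits of the first part and at most $4c$ of the second. It remains to show that $z(a)$ determines $|a|$.

Suppose that $z(a)=z(a')$, and put $j=|a|$ and $j'=|a'|$. Every network has the same output on $(a,b_{j'})$ as on $(a',b_{j'})$:
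\begin{itemize}
\item for an unmixed network that is a function of $a$ alone, this is because $z(a)=z(a')$;
\item for an unmixed network that is a function of $b$ alone, the control assignment is the same;
\item for a mixed network, this is Lemma~\ref{lem:splice}, since $R(a,b_j)=R(a',b_{j'})$.
\end{itemize}
The input $(a',b_{j'})$ has weight $\ell$ and is accepted. So $(a,b_{j'})$ is accepted too, and its weight $j+\ell-j'$ is at least $\ell$. Thus $j\ge j'$, and by symmetry $j=j'$.
\end{proof}

\subsection{The lower bound for networks}

\begin{theorem}\label{thm:networks}
Suppose that $f:\zo^n\to\zo$ starts at $k\le\lceil n/2\rceil$ and that $f=h(g_1,\ldots,g_m)$. Then
\[ \SW(g_1)+\cdots+\SW(g_m)\ \ge\ \frac n{600}\log\frac km. \]
\end{theorem}

Taking $k=\lceil n/2\rceil$, and recalling that the total size is always at least $n$, gives Theorem~\ref{thm:main}.

\begin{proof}
Let $S$ be the total size and let $q=\lfloor2S/n\rfloor$. Since $S\ge qn/2$, it suffices to show that $k/m\le2^{300q}$. This is clear if $k<2^{32q}$. Otherwise set
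\[ \ell=\lfloor k/2^{32q}\rfloor\ \ge\ k/2^{32q+1}. \]

By Lemma~\ref{lem:wlog}, we can restrict to $N\ge k\ge2^{32q}\ell$ variables, each queried at most $q$ times, so that the function starts at $\ell$. Apply Corollary~\ref{cor:buffer}. The buffer variables are set to $0$, so the function on $A\cup B$ still starts at $\ell$, and we are in the setting of Section~\ref{sec:tools} with $c=32q$.

By Lemma~\ref{lem:control}, $\HW_\ell$ is a function of at most $m+128q$ bits, of which at most $129q$ depend on any one variable. Lemma~\ref{lem:info} gives
\[ m+128q\ \ge\ \ell\cdot2^{-258q-1}\ \ge\ k\cdot2^{-290q-2}. \]
Since $m+128q\le129qm\le2^{8q}m$, we conclude that $k/m\le2^{298q+2}\le2^{300q}$.
\end{proof}

\begin{remark}
For $m=1$, Lemma~\ref{lem:info} can be replaced by the observation that $\ell+1$ different weights need $\log(\ell+1)$ bits. That observation gives nothing once $m\ge\log(n+1)$. The information bound is what keeps the size at $\Omega(n\log n)$ for all $m\le n^{1-\varepsilon}$.
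\end{remark}

\section{Proof of Lemma~\ref{lem:key}}\label{sec:proof}

\subsection{Warmup: paths}

We begin with a version of the lemma of~\cite{AM88,BPRS90}. In a coloring of a list, a \emph{change} is a pair of consecutive entries with different colors.

\begin{lemma}\label{lem:line}
Let $(X_a)_{a\in A}$ and $(Y_b)_{b\in B}$ be families of sets of positions in a list, with $|X_a|\le d_1$, $|Y_b|\le d_2$ and $X_a\cap Y_b=\emptyset$ for all $a,b$. Then there are $A'\subseteq A$, $B'\subseteq B$ and a black-and-white coloring of the list such that:
\begin{itemize}
\item $|A'|\ge2^{-(d_1+d_2)}|A|$ and $|B'|\ge2^{-(d_1+d_2)}|B|$;
\item $X_a$ is black for every $a\in A'$, and $Y_b$ is white for every $b\in B'$;
\item there are at most $d_1+d_2$ changes.
\end{itemize}
\end{lemma}

\begin{proof}
We use induction on $d_1+d_2$, the case $d_1+d_2=0$ being trivial. If at least half of the sets $X_a$ are empty, keep those indices and all of $B$, and color everything white. The case in which at least half of the sets $Y_b$ are empty is symmetric.

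Otherwise $d_1,d_2\ge1$. Take the shortest prefix of the list that meets at least half of the sets in one of the two families, say the first. By minimality its last position lies in some $X_a$, and therefore in no $Y_b$. By minimality again, the prefix meets fewer than half of the sets $Y_b$.

Color the prefix black. Keep the indices $a$ for which $X_a$ meets it and the indices $b$ for which $Y_b$ misses it, which is at least half of each family. Apply the induction hypothesis to the rest of the list, with $d_1-1$ in place of $d_1$. The prefix adds at most one change.
\end{proof}

This proves the key lemma when $G$ is a path. List the edges in order, and apply Lemma~\ref{lem:line} to two halves of the family $E_1,\ldots,E_N$. After the contraction, a vertex incident with both $E_A$ and $E_B$ lies between a black edge and a white edge, so each such vertex accounts for a different change.

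\subsection{General case}

Replace each edge by two parallel copies belonging to the same set $E_i$. This does not affect the conclusion, and now $|E_i|\le D:=2d$. All degrees are even, so each component with an edge has an Euler circuit. Orient the edges along these circuits, and write the circuits one after another to obtain a list of all the edges.

The difficulty is that a circuit may pass through a vertex many times, so edges that are far apart in the list can meet in the graph. We will color the edges red, blue and gray. The edges of $E_A$ will be red, the edges of $E_B$ will be blue, and the gray edges will absorb the places where red and blue meet.

\paragraph*{Choosing the red edges.}
Since $N\ge2^{8D}\ell\ge2(D+1)16^D\ell$, there are disjoint sets $A_0,B_0\subseteq[N]$ of size $(D+1)16^D\ell$. Apply Lemma~\ref{lem:line} to $(E_a)_{a\in A_0}$ and $(E_b)_{b\in B_0}$, and call the black edges \emph{red}. We obtain sets $A_1$ and $B_1$ of size at least $(D+1)4^D\ell$ such that every edge of $E_{A_1}$ is red and no edge of $E_{B_1}$ is red. The list has at most $2D$ changes between red and non-red.

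\paragraph*{Anchors.}
Call a vertex \emph{exposed} if it is incident with a non-red edge. Let $e\in E_{A_1}$ be an edge whose circuit is not entirely red. Start at the tail of $e$ and walk backwards along the circuit until the first exposed vertex, which may be the tail itself. Choose a non-red edge incident with this vertex, and call it the \emph{anchor} of $e$. For $a\in A_1$, let $Y_a$ be the set of anchors of the edges in $E_a$. Then $|Y_a|\le D$.

\paragraph*{Choosing the blue edges.}
We want the blue edges to avoid the anchors. Partition $B_1$ into $D+1$ groups of size at least $4^D\ell$. For each $a\in A_1$, there is a group none of whose edges is in $Y_a$. By averaging, there are a group $B_2$ and a set $A_2\subseteq A_1$ of size at least $4^D\ell$ such that $Y_a\cap E_b=\emptyset$ for all $a\in A_2$ and $b\in B_2$.

Apply Lemma~\ref{lem:line} again, with $(E_b)_{b\in B_2}$ as the black family and $(Y_a)_{a\in A_2}$ as the white family. At least $\ell$ indices survive on each side. Let $A\subseteq A_2$ and $B\subseteq B_2$ consist of exactly $\ell$ survivors each. Call a non-red edge \emph{blue} if it is black in this second coloring, and \emph{gray} otherwise. We now have:
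\begin{enumerate}
\item[(i)] every edge of $E_A$ is red, and every edge of $E_B$ is blue;
\item[(ii)] every anchor of an edge of $E_A$ is gray;
\item[(iii)] the three-coloring of the list has at most $4D$ changes.
\end{enumerate}

\paragraph*{Marked vertices.}
Mark a vertex if some circuit enters it on an edge of one color and continues on an edge of another color. Here circuits are read cyclically. A circuit with $p\ge1$ changes in the list has at most $p+1\le2p$ changes cyclically, and a circuit with no changes in the list has none cyclically. By (iii), at most $8D=16d$ vertices are marked.

\paragraph*{Every meeting place contains a marked vertex.}
Call the edges outside $E_A\cup E_B$ \emph{buffer edges}. A vertex of the contracted graph is a connected component of the spanning subgraph formed by the buffer edges. Let $U$ be such a component that is incident with both $E_A$ and $E_B$. Distinct components are disjoint, so the lemma follows once we show that $U$ contains a marked vertex.

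Suppose it does not. All edges incident with $U$ lie on one circuit, and by (i) this circuit has both red and blue edges.

First, \emph{no gray edge is incident with $U$}. By (i), gray edges are buffer edges. If one were incident with $U$, then all vertices of the maximal gray stretch of the circuit containing it would lie in $U$. That stretch ends at a marked vertex.

So every edge incident with $U$ is red or blue, and both colors occur. Since $U$ is connected, some vertex $v\in U$ is incident with a red edge and with a blue edge. In particular, $v$ is exposed. Since $v$ is unmarked, a red edge that enters $v$ is followed by a red edge. Hence some red edge leaves $v$.

Follow the circuit forward from $v$, starting with this red edge. As long as we traverse buffer edges we stay in $U$, and since $U$ has no marked vertex, the next edge is again red. The circuit is not entirely red, so we eventually come to a red edge $e$ that is not a buffer edge. By (i), $e\in E_A$.

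The stretch of the circuit from $v$ to the tail of $e$ lies in $U$ and begins at an exposed vertex. Therefore the backward walk that defines the anchor of $e$ stops within this stretch, and the anchor is incident with $U$. By (ii) the anchor is gray, a contradiction. This proves Lemma~\ref{lem:key}. \qed

\section{Span programs}

For span programs we have no analogue of the Euler circuit. Instead we choose the control variables first, as in~\cite{LRT22}, and then look for free variables that all appear identical from the control side. This needs many more variables, which is why the bound is weaker.

\subsection{A linear buffer}

Consider a span program over a finite field $\F$, with target $t$, that queries each variable at most $q$ times. Let $B$ be a set of control variables and let $O$ be the set of all other variables. Let $W$ be the span of $t$ and of all the vectors labeled by literals of $B$.

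Padding with zero vectors, write $u_{i,1},\ldots,u_{i,q}$ for the vectors labeled $\neg x_i$ and $v_{i,1},\ldots,v_{i,q}$ for those labeled $x_i$. For $T\subseteq O$, define
\[ V(T)=\operatorname{span}\big(\{v_{i,p}:i\in T,\ p\in[q]\}\cup\{u_{i,p}:i\in O\setminus T,\ p\in[q]\}\big),\qquad W(T)=W\cap V(T). \]
For $b\in\zo^B$, let $C(b)\subseteq W$ be the span of the control vectors whose literals are true. Write $(T,b)$ for the input that equals $b$ on $B$ and has its other ones exactly on $T$. Since $t\in W$,
\begin{equation}\label{eq:accept}
(T,b)\text{ is accepted}\iff t\in V(T)+C(b)\iff t\in W(T)+C(b).
\end{equation}

\begin{lemma}\label{lem:linear}
If $|O|\ge\ell\cdot|\F|^{q\dim W}$, then there are a set $A\subseteq O$ of size $\ell$ and subspaces $W^-\subseteq W^+\subseteq W$ such that $\dim W^+-\dim W^-\le2q$ and
\[ W^-\subseteq W(T)\subseteq W^+\qquad\text{for every }T\subseteq A. \]
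\end{lemma}

\begin{proof}
Put $W_0=W(\emptyset)$. By expressing a basis of $W_0$ in terms of the vectors $u_{i,p}$, we obtain linear functionals $\lambda_{i,p}:W_0\to\F$ such that
\begin{equation}\label{eq:rep}
w=\sum_{i\in O}\sum_{p=1}^q\lambda_{i,p}(w)\,u_{i,p}\qquad\text{for all }w\in W_0.
\end{equation}
Choose also a linear map $\pi$ from the ambient space to $W/W_0$ that vanishes on $V(\emptyset)$ and equals the quotient map on $W$. These two requirements are compatible because $W\cap V(\emptyset)=W_0$.

The \emph{type} of $i\in O$ is the tuple $(\lambda_{i,1},\ldots,\lambda_{i,q},\pi(v_{i,1}),\ldots,\pi(v_{i,q}))$. The number of possible types is $|\F|^{q\dim W_0}\cdot|\F|^{q(\dim W-\dim W_0)}=|\F|^{q\dim W}$. So there is a set $A$ of $\ell$ variables with a common type $(\lambda_1,\ldots,\lambda_q,y_1,\ldots,y_q)$. Define
\[ W^-=\{w\in W_0:\lambda_1(w)=\cdots=\lambda_q(w)=0\},\qquad W^+=\{w\in W:\pi(w)\in\operatorname{span}(y_1,\ldots,y_q)\}. \]
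Then $W^-\subseteq W_0\subseteq W^+$, and each of these inclusions has codimension at most $q$.

Let $T\subseteq A$. If $w\in W^-$, then \eqref{eq:rep} expresses $w$ without any vector of a variable in $A$, so $w\in W(T)$. If $w\in W(T)$, then $w$ is an element of $V(\emptyset)$ plus a combination of vectors $v_{i,p}$ with $i\in A$. Applying $\pi$ shows that $w\in W^+$.
\end{proof}

\subsection{The lower bound for span programs}

Theorem~\ref{thm:span-intro} is the case $k=\lceil n/2\rceil$ of the following.

\begin{theorem}
Let $n\ge8$, and suppose that $f:\zo^n\to\zo$ starts at $k\le\lceil n/2\rceil$. Then every span program for $f$ over a finite field $\F$ has size at least
\[ \frac{n}{4\log|\F|}\cdot\min\Big(\log k,\ \frac13\log\log\frac n2\Big). \]
\end{theorem}

\begin{proof}
Let $S$ be the size, let $N$ and $q$ be as in Lemma~\ref{lem:wlog}, and put $\ell=|\F|^{2q}$. Since $S\ge qn/2=n\log\ell/(4\log|\F|)$, it suffices to show that $\ell>k$ or $2^{\ell^3}>N$. Suppose that neither holds.

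By Lemma~\ref{lem:wlog}, restrict to $N$ variables, each queried at most $q$ times, so that the function starts at $\ell$. Let $B$ be any $\ell$ of them, so that $\dim W\le q\ell+1$. Using $\ell\ge4q$ and $\ell\ge16$, we get
\[ \ell+\ell\cdot|\F|^{q\dim W}\ \le\ 2\ell\cdot\ell^{(q\ell+1)/2}\ \le\ \ell^{\ell^2}\ \le\ 2^{\ell^3}\ \le\ N. \]
So Lemma~\ref{lem:linear} applies and provides $A$, $W^-$ and $W^+$.

For $0\le j\le\ell$, choose $T_j\subseteq A$ of size $j$ and $b_j\in\zo^B$ of weight $\ell-j$. The input $(T_j,b_j)$ is accepted, so by \eqref{eq:accept} there is a vector $w_j\in W(T_j)\subseteq W^+$ with $t-w_j\in C(b_j)$. There are $\ell+1$ indices $j$, but $W^-$ has at most $|\F|^{2q}=\ell$ cosets in $W^+$. Hence $w_{j'}-w_j\in W^-$ for some $j<j'$.

Since $W^-\subseteq W(T_j)$, it follows that $w_{j'}\in W(T_j)$. By \eqref{eq:accept}, the input $(T_j,b_{j'})$ is accepted. But its weight is $j+\ell-j'<\ell$, a contradiction.
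\end{proof}

\section{Conclusion}

Theorem~\ref{thm:main} resolves Open Problem~\ref{op}. We close with two directions that it leaves open.

\subsection{Towards a tight bound for span programs}

In a graph, isolating $\ell$ free variables from $\ell$ control variables takes a pool of $2^{O(q)}\ell$ variables. In Lemma~\ref{lem:linear} the pool is exponential in $\ell$, because we ask for identical types. This is the only reason that we get $\log\log n$ instead of $\log n$, and we expect that the upper bound of~\cite{KW93} is the truth.

\begin{conjecture}
Span programs for $\Maj_n$ over $\F_2$ require size $\Omega(n\log n)$.
\end{conjecture}

\subsection{Directed networks}

Our key lemma relies on the fact that a connected set of buffer edges behaves like a single vertex. This fails when edges are directed, that is, for nondeterministic branching programs. Can Razborov's bound for that model be raised to $\Omega(n\log n)$, or even to $\Omega(n\log\log n)$?

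\end{document}
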